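# Continuous solutions of Monge–Ampère equations beyond domination by capacity, and a counterexample to the continuous subsolution problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kołodziej and Nguyen solved $(\omega+dd^cu)^n=c\mu$ with $u$ continuous, on a compact Hermitian manifold, for measures dominated by capacity. We prove this for a strictly larger class of measures, and we characterize the measures for which the equation is continuously and stably solvable. In particular, local subsolutions with modulus of continuity $(\log\log\frac1t)^{-p}$ suffice for $p>1$, where $p>n$ was known. We show that this fails for $p=1$ in every dimension $n\ge2$, which answers Kołodziej's continuous subsolution problem in the negative. We also show that uniqueness fails on Hermitian manifolds of dimension $n\ge3$, even for smooth data.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n$. Write $dd^c=\frac i\pi\partial\bar\partial$, $\omega_u=\omega+dd^cu$, and
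$$\mathcal P=\{\rho\in PSH(\omega):-1\le\rho\le0\},\qquad \mathrm{cap}_\omega(E)=\sup_{\rho\in\mathcal P}\int_E\omega_\rho^n .$$
Measures on $X$ are finite, positive and Borel. An increasing function $h>0$ is *admissible* if $\int_1^\infty x^{-1}h(x)^{-1/n}dx<\infty$. Put $F_h(x)=x/h(x^{-1/n})$. The class $\mathcal F(X,h)$ consists of the measures with $\mu(E)\le F_h(\mathrm{cap}_\omega(E))$ for all Borel sets $E$.

### Known results

Extending Kołodziej's theorem for Kähler manifolds [K98], Kołodziej and Nguyen proved the following.

**Theorem** [KN21, Theorem 1.1]. *If $h$ is admissible, $\mu\in\mathcal F(X,h)$ and $\mu(X)>0$, then $\omega_u^n=c\mu$ for some continuous $\omega$-psh function $u$ and some $c>0$.*

To my knowledge this is still the most general criterion for a continuous solution on $(X,\omega)$. Later work allows degenerate reference forms with $L^p$ or Orlicz densities [GL23, DZZ], or treats non-pluripolar measures with possibly unbounded solutions [ALS].

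The natural candidate for a stronger theorem is that a continuous subsolution suffices. In a strictly pseudoconvex domain this is Kołodziej's *continuous subsolution problem* [DGZ, Question 14]: if $\mu\le(dd^cv)^n$, where $v$ is psh, continuous and zero on the boundary, is the solution of the Dirichlet problem for $\mu$ continuous?

The best general result is due to Kołodziej and Nguyen [KN20]; see also [CZ]. The answer is yes if $v$ has a modulus of continuity $\varpi$ with
$$\int_0^{1/2}\frac{\varpi(t)^{1/n}}{t|\log t|}\,dt<\infty. \tag{1.1}$$
Measures locally dominated in this way lie in some $\mathcal F(X,h)$. The recent paper [HDLH] treats measures with approximate symmetries and leaves the general problem open.

### New results

Moduli of continuity are nondecreasing. We remove the exponent $1/n$ from (1.1) and use the condition
$$\int_0^{1/2}\frac{\varpi(t)}{t|\log t|}\,dt<\infty. \tag{D}$$

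**Theorem A.**

1. *Let $\mu(X)>0$. Suppose that each point has a coordinate neighbourhood on which*
$$\mu\le\nu+(dd^cv)^n,$$
*where $\nu\in\mathcal F(X,h)$ for some admissible $h$, and $v$ is psh with a modulus of continuity satisfying (D). Then $\omega_u^n=c\mu$ for a continuous $\omega$-psh function $u$ and a unique $c>0$. Every bounded solution is continuous.*
2. *If $n\ge2$, every $X$ carries such measures that lie in no $\mathcal F(X,h)$ with $h$ admissible.*
3. *Let $\Omega\Subset\mathbb C^n$ be strictly pseudoconvex. Let $v\in PSH(\Omega)\cap C(\bar\Omega)$ vanish on $\partial\Omega$ and satisfy (D) on compact subsets. If $\mu\le(dd^cv)^n$, then $(dd^cu)^n=\mu$ has a psh solution in $C(\bar\Omega)$ for all continuous boundary data.*

Let $\varpi_p(t)=(\log\log\frac1t)^{-p}$ for small $t$. Condition (1.1) requires $p>n$, while (D) requires $p>1$. The next theorem shows that $p>1$ is the exact range.

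**Theorem B.** *Let $n\ge2$.*

1. *On a ball $B\subset\mathbb C^n$ there are a compactly supported measure $\mu$ and a function $v\in PSH(B)\cap C(\bar B)$ with the following properties. The function $v$ vanishes on $\partial B$, has modulus of continuity $O(\varpi_1)$, and satisfies $\mu\le(dd^cv)^n$. The unique bounded psh solution of $(dd^cu)^n=\mu$ with zero boundary values is discontinuous.*
2. *Suppose that $\inf\{\int_X\omega_u^n:u\in PSH(\omega)\cap L^\infty\}>0$, as holds when $\omega$ is Kähler. Then there is a measure $\mu\geq\omega^n$, locally dominated by Monge–Ampère measures of psh functions with modulus $O(\varpi_1)$, such that $\omega_u^n=c\mu$ has no continuous solution for any $c$.*

We deduce Theorem A(1) from a necessary and sufficient condition, modelled on the Kato class of linear potential theory.

**Definition.** A measure $\mu$ without atoms belongs to $\mathcal K(X)$ if for every $\varepsilon>0$ there is $\delta>0$ with the following property: whenever $\mu(E)<\delta$, there is $\rho\in\mathcal P$ with $1_E\,\mu\le\varepsilon\,\omega_\rho^n$.

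**Theorem C.** *For a measure with $\mu(X)>0$, the following are equivalent.*

(i) *$\mu\in\mathcal K(X)$.*

(ii) *For each bounded Borel $f\ge0$ with $\int f\,d\mu>0$, the equation $\omega_u^n=cf\mu$ has a continuous solution for some $c>0$. Moreover, for each $A>0$,*
$$\mathcal S_A=\{u\in PSH(\omega)\cap L^\infty:\ \sup u=0,\ \omega_u^n\le A\mu\}$$
*is a compact subset of $C^0(X)$.*

On Kähler manifolds the solution is unique up to a constant. On Hermitian manifolds this is known for densities bounded below by a positive constant [KN19], [KN21, Theorem 4.1], [GL23]. That hypothesis cannot simply be dropped.

**Theorem D.** *For $n\ge3$ there are a Hermitian metric $\omega$ on $\mathbb P^n$ and smooth $\omega$-psh functions $u_1,u_2$ such that $\omega_{u_1}^n=\omega_{u_2}^n$ and $u_1-u_2$ is not constant.*

Theorem B gives sharpness on the scale $\varpi_p$. I do not prove that every modulus violating (D) admits a counterexample.

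## 2. Tools

We use Bedford–Taylor theory freely (see [GZ], and [DK] for Hermitian manifolds). This includes quasi-continuity, plurifine locality, integration by parts, and the local comparability of $\mathrm{cap}_\omega$ with the relative capacity $\mathrm{Cap}$. The Chern–Levine–Nirenberg (CLN) inequalities bound $\int_X(1+|u|)\,\omega_\rho^n$ in terms of $\|\rho\|_\infty$, for $\omega$-psh functions $u,\rho$ with $\sup u=0$. We also use the following results.

**(T1) Comparison** [GZ]. Let $u,\psi$ be bounded psh functions on a bounded open set, with $\liminf(u-\psi)\ge0$ at the boundary. If $S$ is a product of $n-1$ currents $dd^c\phi_j$ with $\phi_j$ bounded psh, then
$$\int_{\{u<\psi\}}dd^c\psi\wedge S\le\int_{\{u<\psi\}}dd^cu\wedge S.$$
If $(dd^cu)^n\le(dd^c\psi)^n$ on $\{u<\psi\}$, then $u\ge\psi$. For $s,t>0$,
$$s^n\,\mathrm{Cap}(\{u<\psi-t-s\})\le\int_{\{u<\psi-t\}}(dd^cu)^n. \tag{2.1}$$

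**(T2) Bounded subsolutions** [K95]. On a strictly pseudoconvex domain, suppose $\nu\le(dd^cv)^n$ with $v$ bounded psh and tending to $0$ at the boundary. Then $(dd^cu)^n=\nu$ has a unique bounded psh solution with given continuous boundary values. We write $u_\nu$ for the solution with zero boundary values.

If the domain is a ball $\{|z|<R\}$ and $\nu$ has compact support, the boundary condition on $v$ is unnecessary: replace $v$ by $\max(v-C,C'(|z|^2-R^2))$.

**(T3) Volume and capacity** [ACKPZ]. For Borel subsets of a ball, $\mathrm{Vol}(E)\le C\exp(-\alpha\,\mathrm{Cap}(E)^{-1/n})$ with constants $C,\alpha>0$.

**(T4) Domination** [GL22, Proposition 2.8]. If $u,\psi$ are bounded $\omega$-psh functions and $\omega_u^n\le c\,\omega_\psi^n$ on $\{u<\psi\}$ with $c<1$, then $u\ge\psi$. Adding constants to $\psi$ shows that $\omega_u^n\le c\,\omega_\psi^n$ on all of $X$ forces $c\ge1$.

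**(T5) Convergence** [KN22, Theorem 1.1 and Lemma 2.3]. Let $u_j,\rho_j$ be uniformly bounded $\omega$-psh functions with $\omega_{u_j}^n\le C\omega_{\rho_j}^n$. Suppose that $u_j\to u$ in $L^1$ and that $\rho_j$ converges in capacity, for example decreasingly. Then, along a subsequence, $\omega_{u_j}^n\to\omega_u^n$ weakly and $\int|u_j-u|\,\omega_{\rho_j}^n\to0$.

**(T6) Smooth data.** Every $\omega$-psh function is a decreasing limit of smooth $\rho_j$ with $\omega_{\rho_j}>0$ [BK]. For $\lambda>0$ and a smooth volume form $dV$, the equation $\omega_u^n=e^{\lambda u}dV$ has a smooth $\omega$-psh solution [Ch].

## 3. Proof of Theorem C

If $\rho$ is the average of $\rho_1,\dots,\rho_J\in\mathcal P$, then $\omega_\rho^n\ge J^{-n}\sum\omega_{\rho_j}^n$. Hence $\mathcal K(X)$ is closed under finite sums, and it is clearly closed under positive multiples.

For a measure without atoms, $X$ has finite partitions into sets of arbitrarily small measure. So each $\mu\in\mathcal K(X)$ satisfies
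$$\mu\le A_0\,\omega_{\rho_0}^n\quad\text{for some }A_0>0,\ \rho_0\in\mathcal P. \tag{3.1}$$

If $\mu\in\mathcal K(X)$ and $0\le f\le1$, then $f\mu\in\mathcal K(X)$. Indeed, fix a small $a>0$. On $E\cap\{f\le a\}$ we have $f\mu\le aA_0\omega_{\rho_0}^n$. The set $E\cap\{f>a\}$ has $\mu$-measure at most $a^{-1}\int_Ef\,d\mu$, so the definition applies to it once $\int_Ef\,d\mu$ is small.

The next lemma combines a subsolution with (T4), in the manner of Guedj and Lu [GL23].

**Lemma 3.1.** *If $\mu\in\mathcal K(X)$, then each $\mathcal S_A$ is a compact subset of $C^0(X)$.*

*Proof.* Fix $\eta\in(0,1)$ and let $\delta$ correspond to $\varepsilon=\eta^n/(2A)$. Let $u,\psi$ be bounded $\omega$-psh functions with $\omega_u^n\le A\mu$. We claim that
$$\mu(\{u<\psi-\eta\})<\delta\quad\Longrightarrow\quad u\ge\psi-2\eta(1+\|\psi\|_\infty). \tag{3.2}$$
Let $E=\{u<\psi-\eta\}$, take $\rho$ as in the definition, and set
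$$\phi=(1-\eta)\psi+\eta\rho-\eta\|\psi\|_\infty-\eta\le\psi-\eta .$$
On $\{u<\phi\}\subset E$ we have $\omega_u^n\le\frac12\eta^n\omega_\rho^n\le\frac12\omega_\phi^n$. By (T4), $u\ge\phi$, which gives (3.2).

By (3.1) and CLN, $\mu(\{u<-t\})\le C/t$ for $u\in\mathcal S_A$. Applying (3.2) to $u+t$ and $\psi=0$, with $t$ large, shows that $\mathcal S_A$ is uniformly bounded. Applying it to smooth $\psi_j\downarrow u$ shows that $\psi_j\to u$ uniformly, so $u$ is continuous.

By (T5) with $\rho_j=\rho_0$, every sequence in $\mathcal S_A$ has a subsequence converging in $L^1(\mu)$. By (3.2), this subsequence is uniformly Cauchy. Its limit lies in $\mathcal S_A$. ∎

**Lemma 3.2.** *Suppose that (3.1) holds and $\mu(X)>0$. There is $C_0$ such that, for each $\lambda\in(0,1]$, some bounded $\omega$-psh function $u$ satisfies $\omega_u^n=e^{\lambda u}\mu$ and $e^{\lambda u}\le C_0$.*

*Proof.* Write $\mu=g\,\omega_{\rho_0}^n$. Choose smooth $g_j$ with $0<g_j\le2A_0$ and $g_j\to g$ in $L^1(\omega_{\rho_0}^n)$. Choose $\rho_j\downarrow\rho_0$ as in (T6). After passing to a subsequence of $(\rho_j)$, the volume forms $\mu_j=g_j\omega_{\rho_j}^n$ converge weakly to $\mu$. Solve $\omega_{u_j}^n=e^{\lambda u_j}\mu_j$ by (T6).

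At a minimum point of $u_j-\rho_j$ we have $e^{\lambda u_j}g_j\ge1$. So the $u_j$ are bounded below uniformly in $j$.

Put $\varphi_j=u_j-\sup u_j$. By CLN there is $t$, independent of $j$ and $\lambda$, such that $\mu_j(\{\varphi_j>-t\})\ge\mu(X)/2$ for large $j$. Therefore
$$\tfrac12\mu(X)\,e^{\lambda\sup u_j-t}\le\int_X\omega_{\max(\varphi_j,-t)}^n\le C.$$
Thus $e^{\lambda u_j}\le C_0$, with $C_0$ independent of $j$ and $\lambda$.

By (T5), along a subsequence we have $u_j\to u$ in $L^1$, $\omega_{u_j}^n\to\omega_u^n$, and $\int|e^{\lambda u_j}-e^{\lambda u}|\,d\mu_j\to0$. Finally, $e^{\lambda u}\mu_j\to e^{\lambda u}\mu$ weakly, because $u$ is bounded and quasi-continuous and $\mu_j,\mu\le C\,\mathrm{cap}_\omega$. ∎

**(i) ⇒ (ii).** Compactness is Lemma 3.1. Since $f\mu\in\mathcal K(X)$, it suffices to solve the equation for $f=1$.

Let $u_\lambda$ be given by Lemma 3.2. Then $\varphi_\lambda=u_\lambda-\sup u_\lambda$ lies in $\mathcal S_{C_0}$, and $\omega_{\varphi_\lambda}^n=c_\lambda e^{\lambda\varphi_\lambda}\mu$ with $c_\lambda\le C_0$. Along a sequence $\lambda\to0$ we have $\varphi_\lambda\to u$ uniformly and $c_\lambda\to c$. Hence $\omega_u^n=c\mu$. By (T4), $c$ is positive and is the same for all bounded solutions.

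**(ii) ⇒ (i).** Let $\omega_{u_0}^n=c_0\mu$ with $u_0$ continuous. In particular $\mu$ has no atoms. Put $M=1+\sup_{u\in\mathcal S_{c_0}}\|u\|_\infty$.

Suppose the definition fails for some $\varepsilon$, along sets $E_j$ with $\mu(E_j)\to0$. Put $K=2M^n/(c_0\varepsilon)$ and solve
$$\omega_{u_j}^n=c_j(1+K1_{E_j})\mu,\qquad\sup u_j=0.$$
By (T4), $c_j\le c_0$, so $u_j\in\mathcal S_{c_0(1+K)}$. Along a subsequence, $u_j\to u$ uniformly and $c_j\to c$. Then $\omega_u^n=c\mu$, so $c=c_0$ and $\|u\|_\infty\le M-1$.

For large $j$, the function $\rho=u_j/M$ therefore lies in $\mathcal P$, and
$$\omega_\rho^n\ge M^{-n}\omega_{u_j}^n\ge\tfrac12c_0KM^{-n}1_{E_j}\mu=\varepsilon^{-1}1_{E_j}\mu.$$
This contradicts the choice of $E_j$. ∎

## 4. Proof of Theorem A

Let $B_R=\{|z|<R\}$. In this section $u_\nu$ and $\mathrm{Cap}$ refer to $B_3$.

### The main estimate

As in [KN20], we compare $v$ with its regularization. The new point is to use sublevel sets of $u-\eta v$ rather than of $u$. The mixed terms produced by integration by parts are then bounded by the measure itself, and no $n$-th root is lost.

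**Proposition 4.1.** *Let $v$ be psh on $B_4$, with $-1\le v\le0$ and a modulus of continuity $\varpi$ satisfying (D). For each $\eta\in(0,1)$ there is $\delta>0$ such that $u_\nu\ge-4\eta$ whenever $\nu\le1_{B_1}(dd^cv)^n$ and $\nu(B_1)\le\delta$.*

*Proof.* Let $u=u_\nu$. By (T1), $-1\le v\le u\le0$. For $t>0$ put
$$D(t)=\{u<\eta v-t\},\qquad m(t)=\nu(D(t)).$$
These sets are open and relatively compact in $B_3$. For $r<1$ let $v_r$ be the standard mollification of $v$. On $B_3$ we have $0\le v_r-v\le\varpi(r)$ and $(dd^cv_r)^n\le Cr^{-2n}dV$.

*Step 1: a recursive inequality.* We show that for $s>\varpi(r)$,
$$m(t+2s)\le\Big(\frac2\eta\Big)^{n-1}\frac{\varpi(r)}s\,m(t)+\frac{C}{s\,r^{2n}}\exp\big(-\alpha s\,m(t)^{-1/n}\big). \tag{4.1}$$

Let $\tilde u=\max(u,\eta v-t-s)$ and $g=\tilde u-u$. Then $0\le g\le1$, $g=0$ outside $D(t+s)$, and $g\ge s$ on $D(t+2s)$. With $T=\sum_{j=0}^{n-1}(dd^cv)^j\wedge(dd^cv_r)^{n-1-j}$ we get
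$$s\,m(t+2s)\le\int g\,(dd^cv)^n=\int g\,(dd^cv_r)^n+\int g\,dd^c(v-v_r)\wedge T. \tag{4.2}$$
By (2.1), $\mathrm{Cap}(D(t+s))\le s^{-n}m(t)$. So (T3) bounds the first term on the right by $Cr^{-2n}\exp(-\alpha s\,m(t)^{-1/n})$.

Since $g$ has compact support, the second term equals
$$\int(v_r-v)\,(dd^cu-dd^c\tilde u)\wedge T.$$
By plurifine locality, $dd^cu\wedge T$ and $dd^c\tilde u\wedge T$ agree outside $F=\{u\le\eta v-t-s\}$. So this term is at most $\varpi(r)\int_Fdd^cu\wedge T$.

Put $\psi=\frac\eta2(v+v_r)-t-\frac s2$. Then $F\subset\{u<\psi\}\subset D(t)$ and $T\le(2/\eta)^{n-1}(dd^c\psi)^{n-1}$. Applying (T1) $n-1$ times gives
$$\int_{\{u<\psi\}}dd^cu\wedge(dd^c\psi)^{n-1}\le\int_{\{u<\psi\}}(dd^cu)^n\le m(t).$$
Inserting these bounds in (4.2) proves (4.1).

*Step 2: iteration.* Set
$$r_k=e^{-2^k},\qquad s_k=2\cdot8^n(2/\eta)^{n-1}\varpi(r_k)+2^{-k}.$$
Since $\int_{r_k}^{r_{k-1}}\frac{dt}{t|\log t|}=\log2$, condition (D) gives $\sum s_k<\infty$.

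If $m(t)\le8^{-nk}$, then (4.1) yields
$$m(t+2s_k)\le\tfrac12\,8^{-n(k+1)}+C\,2^k\exp(2n2^k-\alpha4^k)\le8^{-n(k+1)}$$
for all $k\ge k_0$, where $k_0$ does not depend on $\nu$.

Enlarge $k_0$ so that $2\sum_{k\ge k_0}s_k\le\eta$, and take $\delta=8^{-nk_0}$. Starting from $t=\eta$, we obtain $m(2\eta)=0$. By (2.1), the open set $D(3\eta)$ has zero capacity, so it is empty. Thus $u\ge\eta v-3\eta\ge-4\eta$. ∎

### Proof of part (1)

Work in a chart containing $\bar B_4$. Let $\phi$ be psh on $B_3$ with $-\varepsilon\le\phi\le0$. The function
$$\hat\phi=\max(\phi/\varepsilon,\ |z|^2-2) \tag{4.3}$$
equals $\phi/\varepsilon$ on $B_1$, and equals $|z|^2-2$ for $|z|^2\ge2$.

Fix $a\in(0,\frac12]$ with $a\,dd^c|z|^2\le\omega$ on $B_3$. Then $\rho=a(\hat\phi-|z|^2+2)-1$, extended by $-1$, lies in $\mathcal P$. It satisfies $(dd^c\phi)^n\le(\varepsilon/a)^n\omega_\rho^n$ on $B_1$. Consequently, a measure $\sigma$ without atoms and carried by $B_1$ belongs to $\mathcal K(X)$ as soon as
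$$\|u_{1_E\sigma}\|_\infty\to0\quad\text{when }\sigma(E)\to0. \tag{4.4}$$

If $v$ satisfies (D), then after normalizing $v$, Proposition 4.1 gives (4.4) for $\sigma=1_{B_1}(dd^cv)^n$.

Now let $\sigma=1_{B_1}\nu$ with $\nu\in\mathcal F(X,h)$. Here (4.4) follows from Kołodziej's iteration [K98], which we recall. The function $\phi=u_{1_E\sigma}$ exists by (T2), since the theorem of [KN21] supplies a bounded subsolution. Comparability of capacities gives $\sigma\le F_{h_0}(\mathrm{Cap})$ for an admissible $h_0$. By (2.1), $b(t)=\mathrm{Cap}(\{\phi<-t\})$ satisfies
$$s^nb(t+s)\le\min\{\sigma(E),F_{h_0}(b(t))\}.$$
So $b(t)\le e^{-nk}$ implies $b(t+s_k)\le e^{-n(k+1)}$, where $s_k=e\,h_0(e^k)^{-1/n}$ is summable.

Given $\eta>0$, choose $k_0$ with $\sum_{k\ge k_0}s_k\le\eta$. If $\sigma(E)\le\eta^ne^{-nk_0}$, then $b(2\eta)\le e^{-nk_0}$. Hence $b(3\eta)=0$ and $\phi\ge-3\eta$. This proves (4.4).

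The measure $\mu$ of part (1) is dominated by a finite sum of measures of these two kinds. So $\mu\in\mathcal K(X)$, and Theorem C and (T4) give all the assertions. ∎

### Proof of part (2)

In a chart with coordinates $(z',z_n)$, put
$$v=|z'|^2+\sum_{k\ge2}k^{-2}\max\big(2^{-k}\log|z_n-2^{-k}|,\,-1\big),\qquad\mu=1_{B_1}(dd^cv)^n.$$
The discs $\{|z_n-2^{-k}|<2^{-k-2}\}$ are disjoint, and the $k$-th maximum is $O(k2^{-k})$ outside the $k$-th disc. So the sum over $k>j$ is uniformly $O(j^{-2})$. The sum over $k\le j$ has Lipschitz constant $O(e^{2^j})$. Taking $j$ maximal with $e^{2^j}\le t^{-1/2}$ shows that $v$ has modulus $O(\varpi_2)$, which satisfies (D).

Let $E_k=\{|z'|\le\frac12,\ |z_n-2^{-k}|\le e^{-2^k}\}$. Then $\mu(E_k)\ge C^{-1}k^{-2}2^{-k}$. The CLN inequality applied to $\log|z_n-2^{-k}|$ gives $\mathrm{cap}_\omega(E_k)\le C2^{-k}$.

If $\mu\in\mathcal F(X,h)$, these bounds force $h(x)\le C(\log x)^2$ for large $x$. Such an $h$ is not admissible when $n\ge2$. ∎

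### Proof of part (3)

Let $u$ be the bounded solution given by (T2), and let $u_r\downarrow u$ be its mollifications. Fix $\eta>0$. Since $u$ has continuous boundary values, there are arbitrarily large open sets $\Omega'\Subset\Omega$ such that $u_r\le u+\eta$ near $\partial\Omega'$ for small $r$. The sets $E_r=\Omega'\cap\{u<u_r-\eta\}$ satisfy $\mu(E_r)\to0$.

Cover $\overline{\Omega'}$ by finitely many balls whose quadruples are relatively compact in $\Omega$. In each ball, apply Proposition 4.1 to the restriction of $1_{E_r}\mu$. For any $\varepsilon>0$ and small $r$, the resulting potentials $\phi$ satisfy $-\varepsilon\le\phi\le0$.

The functions $\varepsilon\hat\phi$ of (4.3) extend to psh functions on $\mathbb C^n$. Add them, subtract a constant, and take $\varepsilon$ small. This gives a psh function $\chi$ with $-\eta\le\chi\le0$ on $\Omega$ and $(dd^c\chi)^n\ge1_{E_r}\mu$.

Now (T1) gives $u\ge u_r+\chi-\eta\ge u_r-2\eta$ on $\Omega'$. So $u_r\to u$ locally uniformly, and $u$ is continuous. ∎

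## 5. Proof of Theorem B

Use coordinates $z=(\zeta,w,\xi_3,\dots,\xi_n)$; there are no $\xi_j$ when $n=2$. Let
$$P=\{|\zeta|<1,\ |w|<5,\ |\xi_j|<1\},\qquad Q=\{|\zeta|,|w|,|\xi_j|<\tfrac13\}.$$
Fix balls $B\Subset B'$ centred at $0$ with $\bar P\subset B$.

**Proposition 5.1.** *There are a psh function $v$ on $B'$ with modulus of continuity $O(\varpi_1)$, and a sequence of measures $\mu_N$ carried by $P$, with the following properties.*

(a) *$\sum_N\mu_N\le(dd^cv)^n$.*

(b) *Let $u\le0$ be a bounded psh function on $P$ with $(dd^cu)^n\ge\mu_N$ for all large $N$. Then $\{u\le-\frac12\}$ is dense in $Q$.*

The measure $\mu_N$ will sit on $N$ tori close to the graph of a lacunary polynomial. Each torus lowers $u$ by $1/N$ at the centre of the graph, and these effects add up. In the subsolution, the $N$ corresponding terms of size $1/N$ have disjoint supports, so they do not add up. The cost of cutting them off is absorbed by the fixed function $|w|^2$, because the graph oscillates rapidly.

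### Step 1. Lacunary graphs

Let $q=16$. The index $N$ runs over the powers of $2$ that exceed a large constant. The sets $I_N=\{N,\dots,2N-1\}$ are disjoint. Choose a sequence $(c_N)$ that is dense in the unit disc, and put
$$f_N(\zeta)=c_N+N^{-1/2}\sum_{k\in I_N}\zeta^{q^k},\qquad s_N=w-f_N(\zeta).$$
Then $(\zeta,s_N,\xi)$ are global holomorphic coordinates, and $|s_N|<N$ on $B'\cap\{|\zeta|\le1\}$. For fixed $N$ and $k\in I_N$, write
$$x_1=\log|\zeta|,\quad x_2=q^{-30N}\log\frac{|s_N|}N,\quad x_j=\log|\xi_j|\ \ (j\ge3),\qquad a_k=q^kx_1,\quad b_k=q^kx_2 .$$

The closed annuli $R_k=\{\zeta:|a_k+1|\le\frac12\}$ lie in the unit disc and are pairwise disjoint. On $R_k$ the $k$-th term of $f_N'$ dominates. This is the standard estimate for lacunary series (compare [RU]):
$$|\zeta f_N'(\zeta)|\ge\frac{q^k}{\sqrt N}\Big(e^{-3/2}-\sum_{i\ge1}q^{-i}-\sum_{i\ge1}q^ie^{-q^i/2}\Big)\ge\frac{q^k}{8\sqrt N}.$$
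Since $f_N=w-s_N$, it follows that for $\zeta\in R_k$,
$$da_k\wedge d^ca_k=\frac{q^{2k}}{4|\zeta|^2}dd^c|\zeta|^2\le16N\,dd^c|f_N|^2\le32N\,\big(dd^c|w|^2+dd^c|s_N|^2\big).$$

Put $\delta=q^{-3N}$ and
$$g_N=\delta\log(\delta+|s_N|^2),\qquad\Gamma_N=4000\,(|w|^2+g_N),\qquad\tau=\frac{\delta^2}{(\delta+|s_N|^2)^2}\le1 .$$
Then $dd^cg_N=\tau\,dd^c|s_N|^2$. Hence $\Gamma_N$ is psh, and
$$dd^c\Gamma_N\ge\frac{125\,\tau}N\,da_k\wedge d^ca_k\qquad\text{for }\zeta\in R_k. \tag{5.1}$$

### Step 2. The subsolution

Let $\kappa(a)=-\big(\max(1-2|a+1|,0)\big)^3$. This function takes values in $[-1,0]$ and vanishes for $|a+1|\ge\frac12$. At $a=-1$ it equals $-1$ and has one-sided slopes $-6$ and $6$. As distributions, $\kappa''\ge-24|\kappa|^{1/3}$.

Define on $B'$
$$\phi_k=\max(b_k,\kappa(a_k))\ \text{ if }|\zeta|<1,\qquad\phi_k=0\ \text{ otherwise}.$$
Recall that $b_k<0$ for $|\zeta|\le1$. So $\phi_k$ is continuous, takes values in $[-1,0]$, and vanishes unless $\zeta\in R_k$.

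*Claim: $\Gamma_N+\phi_k/N$ is psh on $B'$.*

Only points with $\zeta\in R_k$ need checking. Near a point where $b_k>\kappa(a_k)$, the function equals $\Gamma_N+b_k/N$, which is psh. At a point where $b_k\le\kappa(a_k)$ we have
$$24\,|\kappa(a_k)|^{1/3}<125\,\tau. \tag{5.2}$$
There are two cases.

- If $|s_N|^2\le\delta$, then $\tau\ge\frac14$, and (5.2) follows from $|\kappa|\le1$.
- If $|s_N|^2>\delta$, then $|\kappa(a_k)|\le|b_k|\le q^{-28N}\log(N/\sqrt\delta)\le q^{-27N}$. Also $\tau\ge q^{-6N}/(4N^4)$. So (5.2) holds because $N$ is large.

The strict inequality (5.2) persists in a neighbourhood of the point. There $\Gamma_N+\kappa(a_k)/N$ is psh, by (5.1) and because $\kappa(a_k)=0$ off $R_k$. Its maximum with $\Gamma_N+b_k/N$ is therefore psh, which proves the claim.

Now put
$$\Phi_N=4000\,g_N+\frac1N\sum_{k\in I_N}\phi_k,\qquad v=4000|w|^2+\sum_N\Phi_N+\sum_{j\ge3}\max(x_j,-1).$$
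On $B'$ we have $|s_N|+|\nabla s_N|\le\exp(Cq^{2N})$, so $|g_N|\le Cq^{-N}$. The $\phi_k$ have disjoint supports, so $\|\Phi_N\|_\infty\le C/N$. As $N$ runs over powers of $2$, the series converges uniformly. Its partial sums are psh, by the claim and the disjointness of the $R_k$. Hence $v$ is psh.

To estimate the modulus of continuity, note that $\phi_k=\max(b_k,-1,\kappa(a_k))$ for $|\zeta|<1$. As a function of $s_N$, $\max(b_k,-1)$ has Lipschitz constant at most $\exp(q^{29N})$. So $\Phi_N$ has Lipschitz constant at most $\exp(q^{30N})$.

For small $t$, define $N_*$ by $q^{30N_*}=\frac12\log\frac1t$. If $|z-z'|\le t$, splitting the series at $N_*$ gives
$$|v(z)-v(z')|\le Ct+N_*\sqrt t+\frac C{N_*}\le\frac{C'}{\log\log(1/t)} .$$

### Step 3. The measures, and the proof of (a)

We use the standard toric formula (see [CGSZ]). If $G$ is convex, then $(dd^cG(x))^n$ is invariant under rotations of $\zeta,s_N,\xi_j$. Its image under $x$ is $\lambda_N$ times the real Monge–Ampère measure $E\mapsto\mathrm{Vol}(\partial G(E))$. The constant $\lambda_N>0$ does not depend on $G$.

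Let $y_k=(-q^{-k},-q^{-k},-1,\dots,-1)$. Let $T_k$ be the torus $\{x=y_k\}$, with Haar probability measure $\sigma_k$. The function
$$G_k(x)=\frac1N\Big(\max(b_k,\kappa(a_k))+12(a_k+1)^2\Big)+\sum_{j\ge3}\max(x_j,-1)$$
is convex, since $\kappa''\ge-24$.

Near $T_k\cap B'$ we have $|s_N|^2<\delta$, so $\tau\ge\frac14$. By (5.1), $v-G_k(x)$ is psh there. The set $\partial G_k(y_k)$ is the product of $[0,1]^{n-2}$ with the triangle whose vertices are $(\pm6q^k/N,0)$ and $(0,q^k/N)$. Therefore
$$(dd^cv)^n\ge6\lambda_Nq^{2k}N^{-2}\sigma_k\quad\text{on }B'. \tag{5.3}$$

Define
$$G(x)=\frac1N\sum_{k\in I_N}\max(q^kx_1,\ q^kx_2,\ x_3,\dots,x_n,\ -1),\qquad U_N=G(x),\qquad\mu_N=1_P\,(dd^cU_N)^n.$$
The function $U_N$ is continuous and psh on $\mathbb C^n$. In particular $\mu_N$ has no mass on the hypersurfaces where some $x_j=-\infty$. On $P$, all the $x_j$ are negative.

Since $G$ is piecewise affine, its Monge–Ampère measure sits on its finitely many vertices. At a vertex $y$, the function $G$ is not affine on any segment centred at $y$. In the negative orthant this excludes the following points, where $y^j$ denotes the $j$-th coordinate of $y$.

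- If $y^j>-1$ for some $j\ge3$, then $G$ is homogeneous of degree one near $y$.
- If $y^j<-1$ for some $j\ge3$, or if $y^1\ne y^2$, then $G$ is independent of one variable near $y$.
- In the remaining case, if $y^1=y^2$ is none of the numbers $-q^{-k}$ with $k\in I_N$, then $G$ is affine on a short segment through $y$ in the direction $(1,1,0,\dots,0)$.

Only the points $y_k$ remain. Near $y_k$, the terms of index greater than $k$ do not involve $x_1$ or $x_2$. Hence $\partial G(y_k)\subset[0,2q^k/N]^2\times[0,1]^{n-2}$, and
$$\mu_N\le\sum_{k\in I_N}4\lambda_Nq^{2k}N^{-2}\,1_P\,\sigma_k .$$
All the tori $T_k$ are disjoint, so (5.3) gives (a).

### Step 4. Proof of (b)

Let $H_N(\zeta)$ be the harmonic function on the unit disc with boundary values $|f_N|^2/16$. Then $H_N\ge|f_N|^2/16$, and by Parseval's identity $H_N(0)=(|c_N|^2+1)/16\le\frac18$. Harnack's inequality gives $H_N\le\frac14$ for $|\zeta|\le\frac13$.

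On $\partial P$ we have $U_N+H_N+\frac18\ge0$, by the following three cases.

- If $|\zeta|=1$ or some $|\xi_j|=1$, then $U_N\ge0$.
- If $|w|=5$ and $|s_N|\ge1$, then $U_N\ge-q^{-28N}\log N\ge-\frac18$.
- If $|w|=5$ and $|s_N|<1$, then $|f_N|>4$. So $H_N\ge1$, while $U_N\ge-1$.

Since $H_N$ is pluriharmonic, $(dd^c(U_N+H_N))^n=\mu_N\le(dd^cu)^n$ on $P$. By (T1), $u\le U_N+H_N+\frac18$ on $P$.

Fix $(\zeta,w,\xi)\in Q$ and take a subsequence with $c_N\to w$. Since $|\zeta|<\frac13$, we have $f_N(\zeta)\to w$. At the points $(\zeta,f_N(\zeta),\xi)$ we have $U_N=-1$, and hence $u\le-1+\frac14+\frac18<-\frac12$. This proves Proposition 5.1. ∎

### Conclusion

By (a), the measures $\mu^M=\sum_{N\ge M}\mu_N$ have total mass tending to $0$ as $M\to\infty$.

*Part (1).* For suitable constants, $\max(v-C,C'(|z|^2-R^2))$ is a subsolution for every $\mu^M$ on $B=\{|z|<R\}$. It vanishes on $\partial B$ and has modulus $O(\varpi_1)$.

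Let $u=u_{\mu^M}$ on $B$. If $u$ is continuous, then (b) gives $u\le-\frac12$ on $Q$. By (2.1) with $\psi=0$ and $s=t=\frac18$,
$$0<\mathrm{Cap}(Q,B)\le8^n\mu^M(B).$$
This is false for large $M$. So $u$ is discontinuous for all large $M$.

*Part (2).* Identify a neighbourhood of $\overline{B'}$ with a chart of $X$. Choose a smooth $\theta\le0$ on $\overline{B'}$ with $dd^c\theta\ge\omega$. Given $K>0$, choose $M$ so large that
$$\mu=\omega^n+K\mu^M$$
has mass at most $2\int_X\omega^n$. On $B'$ we have $\mu\le(dd^c(\theta+K^{1/n}v))^n$, and $\mu$ is smooth outside $\bar P$. So $\mu$ is locally dominated as required.

Suppose that $\omega_u^n=c\mu$ with $u$ continuous and $\sup u=0$. The hypothesis on volumes gives $c\ge c_0>0$, with $c_0$ independent of $K$. Applying (b) to $(c_0K)^{-1/n}(u+\theta)$ yields
$$u+\theta\le-\tfrac12(c_0K)^{1/n}\quad\text{on }Q.$$
For large $K$, this contradicts the uniform $L^1$ bound for $\omega$-psh functions with supremum $0$. ∎

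## 6. Proof of Theorem D

Write points of $\mathbb P^n$ as $[z':z'']$ with $z'\in\mathbb C^2$ and $z''\in\mathbb C^{n-1}$. Where $z',z''\ne0$, put
$$t=\log\frac{|z'|}{|z''|},\qquad\alpha=dd^c\log|z'|,\qquad\beta=dd^c\log|z''|,\qquad\gamma=dt\wedge d^ct .$$
These forms are semipositive, of ranks $1$, $n-2$ and $1$, and their sum is positive definite. Consider a combination of them with nonnegative coefficients. It is positive definite if all three coefficients are positive. Since $n\ge3$, it is degenerate otherwise.

For $r\in C_c^\infty(\mathbb R)$, the function $\Psi_r=\int_{-\infty}^tr$ extends smoothly to $\mathbb P^n$, and
$$dd^c\Psi_r=r\alpha-r\beta+r'\gamma.$$

Choose smooth nonnegative functions $p,a,e$ on $\mathbb R$ as follows.

- The function $p$ is positive exactly on $(-1,1)$. It is constant near $0$, nondecreasing for $t\le0$ and nonincreasing for $t\ge0$.
- The zero set of $a$ is $[0,1]$.
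- The zero set of $e$ is $[-1,1]$.

On $\{|t|\le3\}$ put
$$\theta=a(t)\,\alpha+\big(p+a(-t)\big)\beta+\big(\max(-p',0)+e\big)\gamma .$$
This formula defines a smooth form that is positive for $|t|>1$. Gluing with the Fubini–Study form, we extend it to a smooth form $\theta$ on $\mathbb P^n$ that is positive outside $\{|t|\le1\}$.

The form $\theta'=\theta+dd^c\Psi_p$ equals $\theta$ outside $\{|t|\le1\}$. On $\{|t|\le3\}$,
$$\theta'=\big(a(t)+p\big)\alpha+a(-t)\,\beta+\big(\max(p',0)+e\big)\gamma\ge0 .$$
For $t\in[-1,0]$, the $\gamma$-coefficient of $\theta$ and the $\beta$-coefficient of $\theta'$ vanish. For $t\in[0,1]$, the $\alpha$-coefficient of $\theta$ and the $\gamma$-coefficient of $\theta'$ vanish. Hence $\theta^n=\theta'^n$ on all of $\mathbb P^n$.

Take $\chi\in C_c^\infty(-3,3)$ with $\chi=1$ on $[-2,2]$. Put $r=p/2+\varepsilon t\chi$ and $\omega=\theta+dd^c\Psi_r$. On $\{|t|\le3\}$ the coefficients of $\omega$ are
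$$a(t)+\frac p2+\varepsilon t\chi,\qquad a(-t)+\frac p2-\varepsilon t\chi,\qquad\frac{|p'|}2+e+\varepsilon(t\chi)' .$$
For $\varepsilon=0$ they are nonnegative. The first then vanishes only at $t=1$, the second only at $t=-1$, and the third only within $[-1,1]$. At those points the respective $\varepsilon$-terms are positive. So $\omega$ is a Hermitian metric for small $\varepsilon>0$.

The functions $u_1=-\Psi_r$ and $u_2=\Psi_p-\Psi_r$ satisfy $\omega_{u_1}=\theta$ and $\omega_{u_2}=\theta'$. Their difference $\Psi_p$ is not constant. ∎
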